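# Phase coexistence and forbidden tilts for gradient Gibbs states

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the gradient field on $\mathbb Z^d$, $d\ge2$, with bond weight $p\,e^{-q\eta^2/2}+(1-p)e^{-\eta^2/2}$. For $d=2$ and large $q$, Biskup and Kotecký found a value $p_{\rm t}$ with at least two ergodic Gibbs measures of zero tilt. We prove that, for every $d\ge2$ and large $q$, there are exactly two such measures at $p_{\rm t}$ and exactly one at every other $p$. We then follow the transition to non-zero tilts along a lattice axis. For every $p>p_{\rm t}$ the surface tension has an affine segment joining an ordered and a disordered state, and there is an interval of tilts for which no ergodic Gibbs measure exists. The same happens for every $q>1$ once $p$ is close to one, although for $q\le49+20\sqrt6$ the zero-tilt state is unique for all $p$.

## 1. Introduction

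### 1.1. Gradient fields

A gradient field describes an interface by heights $\phi_x\in\mathbb R$, $x\in\mathbb Z^d$. Its energy is $\sum_bV(\eta_b)$, where $\eta_b$ is the height difference across the bond $b$. When $V''$ is bounded away from zero and infinity, each tilt, or mean gradient, belongs to exactly one ergodic Gibbs measure [12], and the surface tension is strictly convex [14]. This picture survives weak non-convex perturbations [8, 9]. Strict convexity also holds for small tilts at low temperature [1].

For a general $V$, a tilt might carry several ergodic measures, or none. Biskup and Kotecký [3] showed that the first possibility occurs. Existence at non-zero tilt is posed as an open problem by Buchholz, Cotar and Schweiger [7]. We show that it can fail, for the potential of [3], which belongs to the class studied in [7].

### 1.2. The potential and earlier work

After rescaling the heights, the potential of [3] is
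$$e^{-V(\eta)}=p\,e^{-q\eta^2/2}+(1-p)\,e^{-\eta^2/2},\qquad q>1,\quad 0<p<1.\tag{1.1}$$
Theorem 2.2 of [3] gives two ergodic zero-tilt measures at one value of $p$, for $d=2$ and large $q$. An extension to higher dimensions is asserted there without proof, and non-zero tilts are left open.

Biskup and Spohn [5] proved that the ergodic zero-tilt measures scale to Gaussian free fields. Buchholz [6] related these measures to a monotone random conductance model. He reproved coexistence in $d=2$, and proved zero-tilt uniqueness for all but countably many $p$. For $d\ge4$ he also obtained uniqueness when $q-1$ or $p(1-p)$ is small. He conjectured that there is at most one exceptional $p$. We confirm this in all dimensions, both for large $q$ and for $q\le49+20\sqrt6\approx97.99$.

Failure of strict convexity is known for some discrete height functions with hard constraints, such as the five-vertex model; see [13].

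## 2. Main results

### 2.1. Gradient Gibbs measures

Fix $d\ge2$ and orient the bonds in the positive coordinate directions. Bonds parallel to $e_1$ are *longitudinal* and the others are *transverse*. Put $h=\log\frac p{1-p}$. Adding a constant to $V$, we write
$$e^{-V(\eta)}=\sum_{\kappa\in\{1,q\}}w(\kappa)\,e^{-\kappa\eta^2/2},\qquad w(1)=1,\quad w(q)=e^h.\tag{2.1}$$
Note that $V(\eta)-\eta^2/2$ is bounded.

A *gradient Gibbs measure* is a law of $\eta=\nabla\phi$ under which the heights in any finite set, given those outside, have density proportional to $e^{-\sum V(\eta_b)}$. A *phase* is a translation-invariant, ergodic gradient Gibbs measure with $E|\eta_b|<\infty$. Its *tilt* is the vector $(E\eta_{(0,e_i)})_{i\le d}$.

As in [3], we extend each measure by stiffnesses $\kappa_b$. Given $\eta$, they are independent, with probabilities proportional to the terms in (2.1). The extension of a phase is ergodic [5, Lemma 3.2]. A bond is *ordered* if $\kappa_b=\kappa_{\rm O}:=q$ and *disordered* if $\kappa_b=\kappa_{\rm D}:=1$. We write $\rho=\rho(\mu)$ for the probability that a longitudinal bond is ordered.

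Let $Q_N=\{0,\dots,N\}^d$, and let $\mathbb B_N$ be the set of bonds touching its interior $\{1,\dots,N-1\}^d$. The partition function with boundary heights $\phi$ is
$$Z_N(\phi)=\sum_{\kappa\in\{1,q\}^{\mathbb B_N}}W_\kappa\,e^{-\mathcal E_\kappa(\phi)/2}.\tag{2.2}$$
Here $W_\kappa$ is the weight of $\kappa$ with zero boundary heights, and $\mathcal E_\kappa(\phi)$ is the minimum of $\sum_{\mathbb B_N}\kappa_b(\nabla_bf)^2$ over all $f$ that equal $\phi$ on the boundary. The *surface tension* at tilt $ue_1$ is
$$s(u)=-\lim_{N\to\infty}N^{-d}\log Z_N(ux_1).$$
Let $h_{\rm t}=h_{\rm t}(d,q)$ be the smallest minimizer of $h\mapsto-s(0)-dh/2$, and let $p_{\rm t}$ be the corresponding value of $p$. We will see that
$$h_{\rm t}=\tfrac1{2d}\log q+O(1).\tag{2.3}$$
Throughout, $C$ and $O(1)$ depend only on $d$. Constants $K$ may also depend on the other parameters.

### 2.2. Phase coexistence

**Theorem 2.1.** *For each $\epsilon\in(0,\frac12)$ there is $q_1=q_1(d,\epsilon)$ such that the following holds for $q\ge q_1$.*

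1. *If $h>h_{\rm t}$, there is exactly one phase of zero tilt, and it has $\rho\ge1-\epsilon$.*
2. *If $h<h_{\rm t}$, there is exactly one phase of zero tilt, and it has $\rho\le\epsilon$.*
3. *If $h=h_{\rm t}$, there are exactly two phases of zero tilt, one of each kind.*

Our principal result concerns non-zero tilts and does not require $q$ to be large.

**Theorem 2.2.** *Let $q_0>1$ and $0<\epsilon<\frac14(1-1/q_0)$. There is $h_0=h_0(d,q_0,\epsilon)$ such that the following holds for all $q\ge q_0$ and $h>h_0$.*

*Every phase of tilt $ue_1$, $u>0$, is either ordered ($\rho\ge1-\epsilon$) or disordered ($\rho\le\epsilon$). If $h\le h_{\rm t}$, all of them are disordered. If $h>h_{\rm t}$, there are $\tau_{\rm t}>0$ and*
$$u_-\in\bigl[\tau_{\rm t}/q,\ (1/q+\epsilon)\tau_{\rm t}\bigr],\qquad u_+\in\bigl[(1-\epsilon)\tau_{\rm t},\ \tau_{\rm t}\bigr]$$
*with these properties:*

1. *The surface tension is affine on $[u_-,u_+]$, with slope $\tau_{\rm t}$.*
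2. *No phase has tilt $ue_1$ with $(1/q+\epsilon)\tau_{\rm t}<u<(1-\epsilon)\tau_{\rm t}$. Phases with $u>0$ below this interval are ordered, and those above it are disordered.*
3. *There is an ordered phase of tilt $u_-e_1$ and a disordered phase of tilt $u_+e_1$.*
4. *We have $\frac12(1-1/q)\tau_{\rm t}^2=\min\{h,\ dh-\frac12\log q\}+O(1)$. If $h_{\rm t}>h_0$, then $\tau_{\rm t}\to0$ as $h\downarrow h_{\rm t}$.*

By (2.3), when $q$ is large this covers every $p>p_{\rm t}$. For any fixed $q>1$ it covers all $p$ close to one. At zero tilt, a lower bound on $q$ is necessary for coexistence.

**Theorem 2.3.** *If $1<q\le49+20\sqrt6$, then for every $p$ there is exactly one phase of zero tilt.*

### 2.3. Discussion

In [3, Sect. 2.3] the transition was expected to persist at moderate tilts and to move to lower $p$. Theorem 2.2 shows that it persists at fixed *stress* $\tau=s'(u)$ and moves to higher $p$. The two phases carry the same stress but have different stiffnesses, so their tilts differ. In particular, ordered and disordered phases do not coexist at a common non-zero axial tilt.

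For $d=2$ and large $q$, comparison with [3, 6] identifies $h_{\rm t}$ as the self-dual value $\frac14\log q$. (The ratio is inverted in the formula printed in [3, Theorem 2.5].)

The phase diagram is not complete. Our method does not treat tilts off the axes. We do not prove uniqueness at non-zero tilt, so phases inside $(u_-,u_+)$ within distance $\epsilon\tau_{\rm t}$ of its ends are not excluded. Intermediate $q$ remains open at zero tilt.

### 2.4. Outline of the proof

A stress along $e_1$ destroys reflection positivity in that direction and preserves it in the others. Transverse chessboard estimates therefore reduce the problem to products of transfer operators in direction $e_1$. These operators are not self-adjoint, so their norms are not automatically controlled by the free energy.

The key step, Proposition 3.5, supplies this control. Inside a pure slab, the sign of the field can be reversed at small cost by inserting dislocations. Transverse reflection positivity shows that dislocations never increase the partition function.

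Section 4 derives a Peierls bound and transfers it to all phases of axial tilt, adapting the forbidden-gap idea of [4]. This gives Theorem 2.2. Section 5 adds the monotonicity found in [6] and proves Theorems 2.1 and 2.3.

## 3. Transfer-operator estimates

### 3.1. The twisted torus

Fix a stress $\tau\ge0$. Let $L\ge4$ be even, $\mathbb T=(\mathbb Z/L\mathbb Z)^{d-1}$ and $n=L^{d-1}$. Consider heights on $\mathbb Z\times\mathbb T$ with $\phi_0=0$ and $\phi_{x+Me_1}=\phi_x+t$, where $t\in\mathbb R$ is free. The gradients and stiffnesses live on the torus $(\mathbb Z/M\mathbb Z)\times\mathbb T$. Put
$$\Xi_{M,L}(\mathcal A)=\sum_\kappa\int\mathbf 1_{\mathcal A}\,e^{\tau nt}\prod_bw(\kappa_b)e^{-\kappa_b\eta_b^2/2}\,dt\prod_{x\ne0}d\phi_x .$$
Let $\Xi_{M,L}$ be the total mass and $\mathbb P_{M,L}$ the normalized measure. Local changes of the heights do not affect $t$, so $\mathbb P_{M,L}$ satisfies the local Gibbs equations for $V$.

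The measure is reflection positive through hyperplanes of sites orthogonal to $e_2,\dots,e_d$. Indeed, given $t$ and the variables on these hyperplanes, the two halves are independent mirror copies; compare [3, Proposition 4.5].

A *plane* is a set $\{j\}\times\mathbb T$ with its bonds. A *layer* consists of two consecutive planes and the bonds between them. Let $X=\{\psi\in\mathbb R^{\mathbb T}:\sum_y\psi_y=0\}$. The state $\xi$ of a plane consists of its centered heights $\psi\in X$ and its stiffnesses. Let $G(\xi)^2$ be the product of the weights of its bonds. For $a\in X$ define
$$T^a(\xi,\xi')=G(\xi)G(\xi')\sqrt n\int_{\mathbb R}\prod_{y\in\mathbb T}e^{-V(\eta_y)+\tau\eta_y}\,dv,\qquad\eta_y=\psi'_y-\psi_y+a_y+v.$$
We call $a$ a *dislocation*. These kernels define Hilbert–Schmidt operators, and $T=T^0$ satisfies
$$\Xi_{M,L}=\operatorname{Tr}T^M,\qquad T^*=JTJ,$$
where $J$ reverses the sign of $\psi$. Set
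$$\Lambda=\Lambda_L=\limsup_{M\to\infty}\,(\operatorname{Tr}T^M)^{1/M}.$$
We will often use the bound $\|Y\|^{2r}\le\operatorname{Tr}(Y^*Y)^r$.

The first lemma is a form of Gaussian domination [11].

**Lemma 3.1.** *For $M\ge2$ and all $a_1,\dots,a_M\in X$, we have $\operatorname{Tr}(T^{a_1}\cdots T^{a_M})\le\operatorname{Tr}T^M$.*

*Proof.* The $\eta$-marginal is also reflection positive through hyperplanes that bisect transverse bonds. To see this, fix $t$, measure the heights in the two halves from mirror base points, and integrate over the height difference $v$ of these points. The halves then interact through
$$\int\prod_xe^{-V(z_x-z'_x+v)}\,dv,$$
where $z,z'$ are their boundary heights. This is a positive mixture of centered Gaussian functions of $z-z'$, hence a positive definite kernel.

The ratio of the two traces is $E\prod_{y\in\mathbb T}f_y$, where $f_y\ge0$ depends only on the longitudinal gradients on the line through $y$. The chessboard estimate [10], with truncation and monotone convergence, bounds it by the geometric mean of the expectations obtained by copying one $f_y$ to all lines. In each such expectation the shifts are constant across every layer. They are absorbed by the integration over $v$ in that layer, so the expectation equals one. ∎

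### 3.2. Spin-wave bounds

Let $h_1=h-\frac12(1-1/q)\tau^2$. Completing the square gives
$$w(\kappa)e^{-\kappa\eta^2/2\pm\tau\eta}=e^{\tau^2/2+h_1\mathbf 1\{\kappa=q\}}\,e^{-\kappa(\eta\mp\tau/\kappa)^2/2}.\tag{3.1}$$
For $\omega\in\{0,1\}^d$ define
$$g(\omega)=h_1\omega_1+h\sum_{i\ge2}\omega_i-\tfrac12(\log q)\max_i\omega_i,\qquad g^\star=\max_\omega g(\omega).$$
At a corner of a unit cube $\square$, let $\omega_i=1$ if the edge of $\square$ in direction $i$ is ordered. Write $\bar g(\square)\le g^\star$ for the average of $g$ over the corners of $\square$.

We work under one of two conditions, in which $\beta$ will be large:

- **(A)** $g(\omega)\le g^\star-\beta$ for every non-constant $\omega$.
- **(B)** $q\ge q_0$, $h\ge\beta$ and $(1-1/q)^2\tau^2\ge\beta$.

These cover the cases we need. If $h_1\ge h/2>0$, then (A) holds with $\beta=h/2$. If $h>0$, $h_1<h/2$ and $q\ge q_0$, then (B) holds with $\beta=(1-1/q_0)h$. If $\tau=0$, then (A) holds for every $h$ with $\beta=\frac1{2d}\log q$, since a vector with $j\ge1$ ones has $g=\frac jdg(1,\dots,1)-\frac{d-j}{2d}\log q$.

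Fix one of the two conditions. An *O-cube* is a unit cube with all bonds ordered. A *D-cube* has all bonds disordered under (A), and all longitudinal bonds disordered under (B). Other cubes are *defective*.

Let $T_{\rm O}$ and $T_{\rm D}$ be the restrictions of the kernel $T$ to layers made of O-cubes and of D-cubes, respectively. Let $T_\kappa$ be its restriction to one configuration $\kappa$ of the layer, and let $\operatorname{def}(\kappa)$ count the defective cubes of $\kappa$.

In $T_\alpha$, $\alpha\in\{{\rm O},{\rm D}\}$, the longitudinal stiffness is constant. The $v$-integral therefore factors out and leaves $e^{-\kappa_\alpha\|\psi'-\psi\|^2/2}$. Hence $T_\alpha$ is self-adjoint and commutes with $J$. Comparing traces gives $\|T_\alpha\|\le\Lambda$.

**Lemma 3.2.** *Suppose a cube $Q$ of side $N$ has $N_\parallel$ ordered longitudinal and $N_\perp$ ordered transverse bonds. Then it has a spanning tree $\mathcal T$ with*
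$$h_1N_\parallel+hN_\perp-\tfrac12\sum_{b\in\mathcal T}\log\kappa_b\le\sum_{\square\subset Q}\bar g(\square)+KN^{d-1}.$$

*Proof.* Choose $\mathcal T$ with as many ordered bonds as possible. Fix one of the $2^d$ corner positions. In each unit cube that has an ordered edge at this corner, select one such edge and direct it away from the corner.

Each site has at most one outgoing edge, and a fixed linear function increases along all selected edges. They thus form a forest, so $\mathcal T$ has at least as many ordered bonds. Every bond away from the boundary belongs to exactly one of the chosen corners. This proves the bound with $g$ at the chosen corner in place of $\bar g$. Now average over the positions. ∎

**Lemma 3.3.** *For all sufficiently large $L$,*
$$n^{-1}\log\Lambda=\tau^2/2+g^\star+O(1).\tag{3.2}$$
*Under (A) or (B), moreover,*
$$\|T_\kappa\|\le\Lambda\exp\bigl\{Cn-2^{-d-2}\beta\operatorname{def}(\kappa)\bigr\}.\tag{3.3}$$

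*Proof.* Restrict $\Xi_{M,L}$ to the translation-invariant configuration given by a maximizer of $g$. Then (3.1) and Hadamard's determinant inequality give the lower bound in (3.2).

Next, $\|T_\kappa\|^L\le\operatorname{Tr}(T_\kappa^*T_\kappa)^{L/2}$. This is a Gaussian integral on the torus with $M=L$, with $\kappa$ repeated by reflection and the stress alternating in sign. Apply (3.1). Write $\zeta_b=\eta_b\mp\tau/\kappa_b$ on longitudinal bonds and $\zeta_b=\eta_b$ on the others.

The integral of $\exp\{-\frac12\sum\kappa_b\zeta_b^2\}$ equals its maximum times the centered integral. In the centered integral keep only the tree of Lemma 3.2 and one bond of the last layer. For large $L$ this yields
$$L\log\|T_\kappa\|\le L^d(\tau^2/2+C)+\sum_\square\bar g(\square)-\tfrac12\min\sum_b\zeta_b^2.\tag{3.4}$$
Since $\Lambda\le\sum_\kappa\|T_\kappa\|$, we obtain (3.2).

Under (A), a defective cube has a non-constant corner, so $\bar g\le g^\star-2^{-d}\beta$. Under (B), the same bound holds for a defective cube whose longitudinal bonds are all ordered, because one of its corners has $g\le g^\star-h$.

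Any other defective cube contains a plaquette with one ordered and one disordered longitudinal bond. The signed sum of $\zeta$ around it is $\pm\tau(1-1/q)$, so the sum of $\zeta_b^2$ on it is at least $\beta/4$. Each bond lies in $2^{d-1}$ cubes, and (3.3) follows from (3.4). ∎

**Lemma 3.4.** *Under (A), $T_{\rm O}T_{\rm D}=0$. Under (B), there is $c=c(d,q_0)>0$ such that $\|T_{\rm O}T_{\rm D}\|\le e^{-cn}\Lambda^2$ for large $L$.*

*Proof.* Under (A), the two layers impose incompatible conditions on their common plane.

Assume (B). Let $A_\lambda$ be multiplication by $e^{-\lambda q\|\nabla\psi\|^2/4}$ times the indicator that the plane is fully ordered. For $0<\lambda<1$,
$$\|T_{\rm O}T_{\rm D}\|\le\|T_{\rm O}A_{-\lambda}\|\,\|A_\lambda T_{\rm D}\|.$$
We bound these norms by traces over $2r$ layers. For fixed stiffnesses, each trace contains the integral
$$z(\theta)=\int_{X^{2r}}e^{-(\mathcal Q+\theta\mathcal Q_0)/2},\qquad\mathcal Q_0=q\sum_{j\text{ even}}\|\nabla\psi_j\|^2,$$
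at $\theta=-\lambda$ or $\theta=\lambda$. Here $\mathcal Q$ is the form without the insertions. We have
$$(\log z)'(\theta)=-\tfrac12\operatorname{tr}\bigl[\mathcal Q_0(\mathcal Q+\theta\mathcal Q_0)^{-1}\bigr].$$

Put $D_i(k)=2-2\cos k_i$ and $D_\perp=\sum_{i\ge2}D_i$. The function
$$\vartheta(q)=\int_{[-\pi,\pi]^d}\frac{qD_\perp}{D_1+qD_\perp}\,\frac{dk}{(2\pi)^d}$$
is strictly increasing. In the D-trace, for $\theta\ge0$, the form $\mathcal Q+\theta\mathcal Q_0$ is at most $1+\theta$ times the form with longitudinal stiffness $1$ and transverse stiffness $q$. Fourier transformation gives
$$z(\lambda)/z(0)\le(1+\lambda)^{-rn(\vartheta(q_0)-o(1))/2},$$
where $o(1)\to0$ as $r,L\to\infty$. In the O-trace, $\mathcal Q-\theta\mathcal Q_0\ge(1-\theta)\mathcal Q$, and so
$$z(-\lambda)/z(0)\le(1-\lambda)^{-rn(\vartheta(1)+o(1))/2}.$$
At $\theta=0$ both traces are at most $\operatorname{Tr}T^{2r}$. Letting $r\to\infty$, we get
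$$\|T_{\rm O}T_{\rm D}\|\le\Lambda^2e^{o(n)}\bigl[(1-\lambda)^{\vartheta(1)}(1+\lambda)^{\vartheta(q_0)}\bigr]^{-n/4}.$$
The bracket exceeds one for small $\lambda$. ∎

### 3.3. Slabs with pure ends

**Proposition 3.5.** *For each $\delta>0$ there is $m=m(d,\delta)\ge2$ such that, for large $L$, all $k\ge0$ and all $\alpha,\alpha'\in\{{\rm O},{\rm D}\}$,*
$$\|T_\alpha^m\,T^k\,T_{\alpha'}^m\|\le e^{\delta n}\Lambda^{k+2m}.$$

*Proof.* We will construct a probability measure $\pi$ on $X^{2m}$ such that, pointwise as kernels,
$$T_\alpha^{2m}J\le e^{\delta n}\int T^{a_1}\cdots T^{a_{2m}}\,\pi(da).\tag{3.5}$$
This suffices. For $Y=T_\alpha^mT^kT_{\alpha'}^m$, the identity $T^*=JTJ$, (3.5) and Lemma 3.1 give
$$\operatorname{Tr}(Y^*Y)^r=\operatorname{Tr}\bigl[(T_{\alpha'}^{2m}J)\,T^k\,(T_\alpha^{2m}J)\,T^k\bigr]^r\le e^{2r\delta n}\operatorname{Tr}T^{2r(k+2m)},$$
and we let $r\to\infty$.

We prove (3.5) separately for each stiffness configuration contributing to $T_\alpha^{2m}$, with $\pi$ independent of that configuration. Rescale heights and dislocations by $\sqrt{\kappa_\alpha}$. The longitudinal stiffnesses become $1$, and the transverse ones are at least $1$. Define
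$$\mathcal Q=\sum_{j=1}^{2m}\|\psi_j-\psi_{j-1}+a_j\|^2+\sum_{j=1}^{2m-1}\sum_b\kappa_{j,b}(\nabla_b\psi_j)^2,$$
and let $\mathcal F(\psi_0,\psi_{2m};a)$ be its minimum over $\psi_1,\dots,\psi_{2m-1}\in X$. The Gaussian determinant does not depend on $a$ or on the end values, and $G$ is even. Thus it is enough to show
$$\int e^{-\mathcal F(\psi,\psi';a)/2}\,\pi(da)\ge e^{-\delta n-E/2},\qquad E:=\mathcal F(\psi,-\psi';0).\tag{3.6}$$
Let $H_0=\psi,H_1,\dots,H_{2m}=-\psi'$ be the minimizer defining $E$.

Let $\pi_\theta$ be the Gaussian law on $X$ with density proportional to $e^{-\|\nabla a\|^2/2\theta}$. For $f,a^*\in X$ we claim
$$\int e^{-\|f+a-a^*\|^2/2}\,\pi_\theta(da)\ge\exp\Bigl\{-C\theta^{1/3}n-\tfrac12\|f\|^2-\tfrac1{2\theta}\|\nabla a^*\|^2\Bigr\}.\tag{3.7}$$
The last two terms come from evaluating the total exponent at $a=a^*$. The determinant factor is $\prod(1+\theta/\lambda_i)^{-1/2}$, over the non-zero Laplacian eigenvalues of $\mathbb T$. It is bounded using $\log(1+x)\le3x^{1/3}$ and $\sum\lambda_i^{-1/3}\le Cn$.

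*Large $E$.* Let $a_1,a_{2m}$ be independent with law $\pi_{32d}$, and let the other dislocations vanish. Use the trial field $\psi_j=0$ for $0<j<2m$, with $a_1^*=\psi$ and $a_{2m}^*=-\psi'$. We have
$$\|\nabla\psi\|^2\le2\|\nabla H_1\|^2+8(d-1)\|H_1-H_0\|^2\le8dE,$$
and likewise for $\psi'$. By (3.7), the integral in (3.6) for this law is at least $e^{-C_1n-E/4}$, with $C_1=C_1(d)$. This is at least $e^{-E/2}$ when $E\ge4C_1n$.

*Small $E$.* If $E<4C_1n$, some $j\in\{1,\dots,2m-1\}$ has $\|\nabla H_j\|^2\le4C_1n/m$. Use the trial field $\psi_i=H_i$ for $i\le j$ and $\psi_i=-H_i$ for $i>j$. It ends at $\psi'$. With the single dislocation $a_{j+1}^*=2H_j$, its energy is exactly $E$. If $a_{j+1}$ has law $\pi_{m^{-1/2}}$ and the other dislocations vanish, (3.7) gives the lower bound
$$\exp\bigl\{-Cm^{-1/6}n-8C_1m^{-1/2}n-E/2\bigr\}.$$

Take for $\pi$ the uniform mixture of these $2m$ laws. Then (3.6) holds once $m$, and then $L$, is large. ∎

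## 4. Proof of phase coexistence

### 4.1. A Peierls bound on tori

Tile the lattice by closed boxes of size $2m\times B\times\dots\times B$, called *cells*. A cell is *good* if it and its successor in direction $e_1$ together consist only of O-cubes, or only of D-cubes. Otherwise it is *bad*. Adjacent good cells have the same type.

**Proposition 4.1.** *Fix $\epsilon\in(0,1)$, $q_0>1$ and one of the conditions (A), (B). There are $\beta,m,B$ such that, under this condition and for large $L\in2B\mathbb N$,*
$$\Xi_{M,L}(\text{all cells in }S\text{ are bad})\le e^{o(M)}\Lambda^M\epsilon^{|S|}$$
*uniformly in $S$, as $M\to\infty$ in $4m\mathbb N$. Under (A) one can take $B=1$ and $m=m(d)$.*

*Proof.* Under (B), take $c$ from Lemma 3.4 and $\delta=c/4$. Under (A), take $\delta=1$ and $B=1$, and let $c\ge4$ be arbitrary. Take $m$ from Proposition 3.5. By increasing $B$ under (B), or $c$ under (A), arrange that
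$$4\cdot3^{2m}e^{-cB^{d-1}/4}\le\epsilon/2.\tag{4.1}$$

A *column* is a full row of cells in direction $e_1$. There are $n'=n/B^{d-1}$ columns. A *slice* is the intersection of a column with a layer. Neighboring cubes in a slice share a longitudinal bond. So a slice is *pure*, of type O or D, or else it contains a defective cube and is called *defective*.

Let $\mathcal N$ be the number of stiffness configurations of a slice. If a defective slice is reflected over its layer, the result $\kappa$ has $\operatorname{def}(\kappa)\ge n'$. By (3.3) we can choose $\beta$ so that
$$\|T_\kappa\|\le\Lambda\,e^{-cn}\mathcal N^{-n'}.\tag{4.2}$$

For an event $\mathcal A$ in a column, let $\mathfrak z(\mathcal A)$ be the $n'$-th root of the $\Xi_{M,L}$-mass of the event that the reflections of $\mathcal A$ occur in all columns. The chessboard estimate bounds the mass of an intersection of events, one in each column, by the product of their $\mathfrak z$'s. Also, $\mathfrak z$ is subadditive. See [2, 10] for both facts.

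Columns that miss $S$ contribute $\Xi_{M,L}^{1/n'}$, and $\Xi_{M,L}\le e^{o(M)}\Lambda^M$. It therefore suffices to prove, for non-empty $S$ in one column, that
$$\mathfrak z(S\text{ is bad})\le(K_L\Lambda^M)^{1/n'}\epsilon^{|S|},\tag{4.3}$$
with $K_L$ independent of $M$ and $S$.

Decompose the event according to the maximal runs of consecutive bad cells that meet $S$. Let $\ell\ge|S|$ be their total length. They are determined by assigning to each element of $S$ a number of extra cells on either side, so there are at most $2^{\ell+|S|}\le4^\ell$ choices.

Assign to each cell the $2m$ slices from its middle to the middle of its successor. For every slice assigned to a run, specify its type if it is pure, and its full configuration if it is defective. After reflection, the mass of the specified event is bounded by the trace of a product of operators. We estimate the factors.

The cells just before and after a run are good. So each stretch between consecutive runs begins and ends with $m$ pure layers, whose types are determined by the specification. Proposition 3.5 applies to it. There are at most $\ell$ stretches, and together they cost at most $e^{\delta n\ell}$ beyond the powers of $\Lambda$.

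A bad cell and its successor contain a *witness*: a defective slice, or two consecutive pure slices of different types. The first cell of a run is pure, and so is the cell following the run. Hence the witness lies among the slices assigned to the run. Taking every second cell gives at least $\ell/2$ disjoint witnesses; this also holds when the whole column is bad. Each witness gains a factor $e^{-cn}$, by (4.2) or by Lemma 3.4 and its adjoint. The remaining pure layers have norm at most $\Lambda$.

To bound the trace, use Hilbert–Schmidt norms for two factors inside a run and operator norms for the rest. This costs a constant $K_L$. A specification with $j$ defective slices thus has reflected mass at most
$$K_L\Lambda^Me^{-cn\ell/4}\mathcal N^{-jn'}.$$
Take $n'$-th roots and sum over the specifications. This gives
$$\mathfrak z(S\text{ is bad})\le(K_L\Lambda^M)^{1/n'}\sum_{\ell\ge|S|}\bigl(4\cdot3^{2m}e^{-cB^{d-1}/4}\bigr)^\ell,$$
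and (4.1) implies (4.3). ∎

### 4.2. The thermodynamic limit

The arguments of this subsection are of a standard kind; compare [12, 14]. We use the following *pinning inequality*. The marginal density of $k$ coordinates of a Gaussian vector is at most $\prod_{i\le k}(A_{ii}/2\pi)^{1/2}$, where $A$ is the precision matrix. Hence a partition function is at least $K^{-k}$ times the one in which $k$ heights are fixed at arbitrary values. This holds for each $\kappa$ separately.

**Lemma 4.2.** *The limit $s(u)$ exists and is even, convex and $C^1$. On $(0,\infty)$, the function $R(u)=u/s'(u)$ is continuous and non-decreasing, takes values in $[1/q,1]$, and tends to $1$ at infinity.*

*Proof.* Pack $Q_{N'}$ with translates of $Q_N$, and pin the sites outside their interiors to $ux_1$. This gives
$$\liminf_{N'\to\infty}N'^{-d}\log Z_{N'}(ux_1)\ge N^{-d}\log Z_N(ux_1)-K/N,$$
so the limit exists. Now pin instead to a profile whose slope alternates between $u+v$ and $u-v$ on slabs of thickness $N$. The mismatch at the outer boundary costs $O(N^2N'^{d-1})$. This gives midpoint convexity. Since $s(u)-u^2/2$ is bounded, $s$ is convex.

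By (2.2), $\log Z_N(ux_1)$ is convex in $u^2$. So $s$ is convex in $u$ and concave in $u^2$, which forces its one-sided derivatives to agree for $u>0$. It also shows that $s'(u)/u$ is non-increasing. Finally, $1-o(1)\le N^{-d}\mathcal E_\kappa(x_1)\le q$ gives the range of $R$ and $s'(0)=0$. Boundedness of $s(u)-u^2/2$ gives the limit at infinity. ∎

Let $\mathbb Q_N^u$ be the law of $\kappa$ proportional to $W_\kappa e^{-u^2\mathcal E_\kappa(x_1)/2}$.

**Lemma 4.3.** *Let $\mu$ be a phase of tilt $ue_1$. Then $E\eta_b^2<\infty$, and $N^{-d}\log Z_N(\phi)\to-s(u)$ in probability. Uniformly over events $\mathcal A$ depending on $(\kappa_b)_{b\in\mathbb B_N}$,*
$$\mu(\mathcal A)\le o(1)+e^{o(N^d)}\,\mathbb Q_N^u(\mathcal A).\tag{4.4}$$

*Proof.* Let $H$ be the ordinary harmonic extension of the boundary heights of $Q_N$. Given these heights, the density of $\phi-H$ is within a factor $e^{KN^d}$ of that of a Gaussian free field. So $\|\nabla(\phi-H)\|^2\le KN^d$ with probability tending to one.

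The ergodic theorem then gives $\sum_{\mathbb B_N}|\nabla H|\le KN^d$ with probability tending to one. Since $\nabla H$ is harmonic, it is bounded by a constant on the concentric box of half the size. The average of $\eta^2$ over that box is thus bounded with probability tending to one. Ergodicity implies $E\eta_b^2<\infty$.

The cocycle $\chi_x=\phi_x-\phi_0-ux_1$ has centered, square-integrable, ergodic increments. The mean ergodic theorem gives $E\chi_x^2=o(|x|^2)$. Multiply $\chi$ by a cutoff that equals one on the boundary and vanishes beyond distance $\delta N$ from it. Using the product as a trial function gives
$$E\sup_\kappa\mathcal E_\kappa(\chi)\le K\delta N^d+\delta^{-2}o(N^d).$$
Since $\delta$ is arbitrary and $\mathcal E_\kappa^{1/2}$ is a seminorm,
$$\sup_\kappa|\mathcal E_\kappa(\phi)-u^2\mathcal E_\kappa(x_1)|=o(N^d)\quad\text{in probability}.$$
The remaining claims follow from (2.2) and the Gibbs property. ∎

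Define $P(\tau)=\max_u\{\tau u-s(u)\}$.

**Lemma 4.4.** *Consider torus measures with $M\ge L\to\infty$ and parameters converging to $(h,\tau)$. Then $(Mn)^{-1}\log\Xi_{M,L}\to P(\tau)$, and $E\eta_b^2$ stays bounded. Every limit point is a mixture of phases whose tilts $ue_1$ satisfy $s'(u)=\tau$. In particular, such a phase exists for every $\tau\ge0$.*

*Proof.* Pack the torus with $j$ translates of $Q_N$ in a regular array. Let $\mathcal G$ be the set of sites outside their interiors, so that $|\mathcal G|\le CMn/N$ for large $L$. Pin $t=uM$, and pin $\phi=ux_1$ on $\mathcal G$. For any event $\mathcal A$ as in Lemma 4.3, we get
$$\Xi_{M,L}(\mathcal A\text{ occurs in every box})\ge n^{-1/2}e^{\tau uMn-K|\mathcal G|}\bigl[Z_N(ux_1)\,\mathbb Q_N^u(\mathcal A)\bigr]^j.\tag{4.5}$$
With $\mathcal A$ the sure event, this gives $\liminf(Mn)^{-1}\log\Xi_{M,L}\ge P(\tau)$.

In terms of differential entropy,
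$$\log\Xi_{M,L}=\operatorname{Ent}(\phi,t)+\tau nEt-E\sum_bV(\eta_b).$$
Use as coordinates the gradients on a spanning tree of $\{0,\dots,M-1\}\times\mathbb T$ and on one bond of the last layer. With $v=\max_bE\eta_b^2$, we find
$$-K\le\tfrac12\log v+\tau\sqrt v-v/2.$$
So $v$ is bounded. Limit points therefore exist, and they are translation-invariant gradient Gibbs measures.

Let $\mu$ be a limit point, and let $U$ be the tilt of its random ergodic component. For $i\ge2$, apply reflection positivity in $\{x_i=0\}$ to the hyperbolic tangent of the average $i$-th gradient over $Q_N$. Reflection reverses this gradient. Letting $N\to\infty$ gives $-E\tanh^2U_i\ge0$, so $U_i=0$ almost surely.

Now apply the entropy identity to the marginal of $(\phi_{\mathcal G},t)$. The set $\mathcal G$ is connected, so this marginal has entropy at most $K|\mathcal G|$. Hence
$$\log\Xi_{M,L}\le K|\mathcal G|+\tau nEt+j\,E\log Z_N(\phi).$$
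The function $N^{-d}\log Z_N(\phi)$ is continuous, local and bounded above uniformly in $N$. Pass to the limit $\mu$ and then let $N\to\infty$. Lemma 4.3 and Fatou's lemma give, along the subsequence,
$$\limsup\,(Mn)^{-1}\log\Xi_{M,L}\le E[\tau U_1-s(U_1)]\le P(\tau).$$
Equality must hold, so $s'(U_1)=\tau$ almost surely. ∎

It follows that $n^{-1}\log\Lambda_L\to P(\tau)$. By (3.2),
$$P(\tau)=\tau^2/2+g^\star+O(1).\tag{4.6}$$
At $\tau=0$ this reads $-s(0)=\max\{0,dh-\frac12\log q\}+O(1)$, which proves (2.3).

### 4.3. Ordered and disordered phases

We recall the Peierls argument in the form we need. Two sites are $*$-adjacent if their $\ell^\infty$-distance is one. Let $A\subset\mathbb Z^d$ be finite and $*$-connected. Its *exterior boundary* consists of the sites $*$-adjacent to $A$ in the infinite nearest-neighbor component of $A^c$. This boundary is nearest-neighbor connected [15].

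Suppose each finite set $S$ of sites is entirely bad with probability at most $\epsilon^{|S|}$, where $\epsilon$ is small. Counting the bad $*$-clusters that contain or surround a site shows that the good sites have a unique infinite component, the *sea*. We call the $*$-components of its complement *islands*. A given site lies in an island of diameter at least $k\ge0$ with probability at most $(C\epsilon)^{k+1}$.

Call a lattice site *mixed* if its $2d$ bonds do not all have the same stiffness.

**Proposition 4.5.** *For each small $\epsilon>0$ and each $q_0>1$ there is $\beta$ with the following property. Let $\mu$ be a phase of tilt $ue_1$, $u\ge0$, and suppose (A) or (B) holds at $\tau=s'(u)$. Then one of these alternatives holds:*

- **(O)** *$\rho\ge1-\epsilon$ and, if $u>0$, $R(u)\le1/q+\epsilon$.*
- **(D)** *$\rho\le\epsilon$ and, if $u>0$, $R(u)\ge1-\epsilon$.*

*Under (A), the density bounds hold for bonds of every direction, and*
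$$\mu(\text{all sites of }S\text{ are mixed})\le\epsilon^{|S|}.\tag{4.7}$$

*Proof.* Apply Proposition 4.1 with a sufficiently small $\epsilon'$.

*Step 1: the Peierls bound holds for $\mu$.* Fix a finite set $S$ of cells and $\delta>0$. For $N\in2mB\mathbb N$, place $k$ disjoint translates of $S$, together with their successors, in the interior of $Q_N$, with $k$ of order $N^d$. Let $\mathcal A$ be the event that at least $(\epsilon'^{|S|}+\delta)k$ of these translates are entirely bad.

Tile the torus by $j$ copies of $Q_N$, and let $Y$ count the bad translates in all copies. For $\lambda\ge0$, expanding a product and using Proposition 4.1 gives
$$\Xi_{M,L}(e^{\lambda Y})\le e^{o(M)}\Lambda^M\bigl[1+(e^\lambda-1)\epsilon'^{|S|}\bigr]^{jk}.$$
By the binomial Chernoff bound, the left side of (4.5) is at most $e^{o(M)}\Lambda^Me^{-2\delta^2jk}$. Let $M\to\infty$ and then $L\to\infty$. Since $P(\tau)=\tau u-s(u)$, we obtain
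$$\mathbb Q_N^u(\mathcal A)\le e^{-2\delta^2k+o(N^d)}.$$
By (4.4), $\mu(\mathcal A)\to0$. Translation invariance now gives $\mu(S\text{ is bad})\le\epsilon'^{|S|}$.

*Step 2: densities.* Apply the Peierls argument to the lattice of cells. All longitudinal bonds in the sea have the same stiffness. Any two longitudinal bonds therefore differ with probability at most $C\epsilon'$. Ergodicity gives $\rho(1-\rho)\le C\epsilon'$.

Under (A), every mixed site lies in a bad cell, and the size of a cell depends only on $d$. This gives (4.7), with a constant $\epsilon''$ in place of $\epsilon$ that tends to zero with $\epsilon'$. The bonds touching the sea of unmixed sites share one stiffness, which is non-random by ergodicity. This proves the density bounds for all directions.

*Step 3: the bounds on $R$.* Let $u>0$. Since $s$ is differentiable as a function of $u^2$, the exponential Chebyshev inequality shows that $N^{-d}\mathcal E_\kappa(x_1)$ concentrates at $s'(u)/u$ under $\mathbb Q_N^u$, with errors exponentially small in $N^d$. By (4.4),
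$$N^{-d}\mathcal E_\kappa(x_1)\to1/R(u)\quad\text{in }\mu\text{-probability}.\tag{4.8}$$
The Cauchy–Schwarz inequality on the longitudinal bonds gives $R(u)\le\rho/q+1-\rho$. This settles the case where $\rho$ is close to one.

Suppose $\rho$ is small and (A) holds. Let $D_x$ be the diameter of the cluster of ordered bonds at $x$. Such clusters lie in islands, so $ED_x^2\le C\epsilon''$. On each cluster inside the interior of $Q_N$, let $f$ be the minimum of $x_1$ over the cluster. Elsewhere let $f=x_1$.

An ordered bond contributes to the energy of $f$ only if its cluster meets the boundary. The expected total of these contributions is $o(N^d)$. On any bond $(x,y)$, the gradients of $f$ and $x_1$ differ by at most $D_x+D_y$. Thus (4.8) gives $1/R(u)\le1+C\epsilon''$.

Suppose instead that $\rho$ is small and (B) holds. Keeping only a spanning tree of the interior and one bond to the boundary, Lemma 3.2 gives
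$$\log W_\kappa\le(g^\star+C)N^d+(h-h_1)N_\parallel+o(N^d).$$
By (4.4), the configurations with $\mu$-typical values of $N_\parallel$ and $\mathcal E_\kappa(x_1)$ carry a fraction $e^{-o(N^d)}$ of $Z_N(ux_1)$. Hence
$$-s(u)\le g^\star+C+\tfrac12\tau^2\rho-\frac{u^2}{2R(u)}.$$
Add $\tau u$, substitute $u=\tau R(u)$, and compare with (4.6). This yields $R(u)\ge1-\rho-C/\tau^2$, which suffices because $\tau^2\ge\beta$. ∎

**Lemma 4.6.** *Fix $h\ne h_{\rm t}$, and suppose (A) holds, with $\beta$ from Proposition 4.5, for all small $\tau\ge0$. Then all phases of tilt $ue_1$ with $u\ge0$ small satisfy (O) if $h>h_{\rm t}$, and (D) if $h<h_{\rm t}$.*

*Proof.* Write $F_u(h)=-s(u)$, and let $\bar\rho\in[0,d]$ be the number of ordered bonds per site in such a phase. Restricting (2.2) to typical configurations and using (4.4) gives
$$F_u(h_{\rm t})\ge F_u(h)+\bar\rho\,(h_{\rm t}-h).$$
By definition, $F_0(h_{\rm t})\le F_0(h)+\frac d2(h_{\rm t}-h)$. Hence $(\bar\rho-d/2)(h-h_{\rm t})\ge-o(1)$ as $u\to0$. Proposition 4.5 allows only $\bar\rho\le d\epsilon$ or $\bar\rho\ge d(1-\epsilon)$. ∎

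### 4.4. Proof of Theorem 2.2

Choose $h_0>0$ so that, for $h>h_0$, Proposition 4.5 applies at every $\tau\ge0$, with (A) holding for small $\tau$. This gives the dichotomy. By Lemma 4.4, phases of arbitrarily small positive tilt exist.

If $h<h_{\rm t}$, Lemma 4.6 and the monotonicity of $R$ give $R\ge1-\epsilon$ on $(0,\infty)$. The convex $C^1$ function $s$ depends continuously on $h$, and therefore so does $R(u)$. Thus $R\ge1-\epsilon$ also at $h=h_{\rm t}$. In both cases (O) is impossible for $u>0$.

Let $h>h_{\rm t}$. Then $R\le1/q+\epsilon$ near zero, while $R\to1$ at infinity. So
$$I=\{u>0:\ 1/q+\epsilon<R(u)<1-\epsilon\}$$
is a non-empty bounded open interval. By Proposition 4.5, no phase has tilt $ue_1$ with $u\in I$. Phases below $I$ are ordered and phases above it are disordered.

If $s'$ were not constant on $I$, some level set $\{s'=\tau\}$ would be contained in $I$. This contradicts Lemma 4.4. Hence $s'$ equals a constant $\tau_{\rm t}$ on $I$. There $R(u)=u/\tau_{\rm t}$, so
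$$I=\bigl((1/q+\epsilon)\tau_{\rm t},\ (1-\epsilon)\tau_{\rm t}\bigr).$$
Set $[u_-,u_+]=\{s'=\tau_{\rm t}\}$. The bounds on $u_\pm$ follow from $1/q\le R\le1$. This proves parts 1 and 2.

For part 3, take $\tau_j\uparrow\tau_{\rm t}$. By Lemma 4.4, we can choose growing tori with stress $\tau_j$ and mean longitudinal gradient less than $u_-$. A limit point has mean longitudinal gradient at most $u_-$. By the same lemma, its ergodic components have tilts in $[u_-,u_+]e_1$. So almost all of them have tilt $u_-e_1$. Taking $\tau_j\downarrow\tau_{\rm t}$ gives $u_+$.

For part 4, put $y=\frac12(1-1/q)\tau^2$ and $y_*=\min\{h,dh-\frac12\log q\}$, and let $y_{\rm t}$ correspond to $\tau_{\rm t}$. Then (4.6) reads
$$P(\tau)-\frac{\tau^2}{2q}=dh-\tfrac12\log q+(y-y_*)_++O(1).$$
As a function of $y$, the left side has derivative $(R-1/q)/(1-1/q)$ almost everywhere. This lies in $[0,\frac14]$ below $y_{\rm t}$ and in $[\frac34,1]$ above it. Comparing the increments of both sides between $y_{\rm t}$ and $(y_*)_+$ gives $y_{\rm t}=(y_*)_++O(1)$. By (2.3), $y_*\ge-C$, and the formula follows.

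Finally, suppose $h_{\rm t}>h_0$ and fix $u>0$. As $h\downarrow h_{\rm t}$, $R(u)$ tends to a value at least $1-\epsilon$. So eventually $(1/q+\epsilon)\tau_{\rm t}<u$, which shows that $\tau_{\rm t}\to0$. ∎

## 5. Monotonicity arguments

### 5.1. Preliminaries

We use the following results of Buchholz [6]; see also [5, Lemma 3.4].

- The conditional laws of $\mathbb Q_N^0$ on finite sets of bonds converge, as the box exhausts $\mathbb Z^d$, to a continuous specification.
- Taking the $\kappa$-marginal is a bijection from the zero-tilt phases to the translation-invariant ergodic Gibbs measures of this specification.
- The specification has a stochastically smallest Gibbs measure $\nu^-$ and a largest one $\nu^+$. Both are translation invariant and ergodic, and satisfy the FKG inequality.

In a box with zero boundary heights, let $\Pi$ be the covariance matrix of $(\sqrt{\kappa_b}\,\eta_b)$ given $\kappa$. It is an orthogonal projection whose rank is the number of interior sites. Let $c_b$ be the effective conductance between the ends of $b$ when $b$ is removed. The determinant in $W_\kappa$ depends on $\kappa_b$ through the factor $\kappa_b+c_b$. Allowing real stiffnesses, we have
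$$\Pi(b,b)=\frac{\kappa_b}{\kappa_b+c_b},\qquad\frac{\partial\,\Pi(b,b)}{\partial\log\kappa_b}=\Pi(b,b)-\Pi(b,b)^2=\sum_{b'\ne b}\Pi(b',b)^2.\tag{5.1}$$

### 5.2. Proof of Theorem 2.1

For large $q$, condition (A) holds with large $\beta$ for every $h$ and all small $\tau$. Zero-tilt phases exist by Lemma 4.4, and for $h\ne h_{\rm t}$ their type is given by Lemma 4.6.

At $h_{\rm t}$ both types occur. Indeed, choose growing tori with $\tau=0$, $h\downarrow h_{\rm t}$ and density of ordered bonds above $\frac12$. By Lemma 4.4 a limit point is a mixture of zero-tilt phases, and some of them must be ordered. Taking $h\uparrow h_{\rm t}$ gives a disordered phase.

Every ergodic Gibbs measure $\nu$ lies between $\nu^-$ and $\nu^+$. It therefore has the same type $\alpha$ as one of them, which we call $\nu'$. It remains to prove $\nu=\nu'$. We use a contraction argument for contour probabilities, in the spirit of the classical contour equations of Minlos and Sinai.

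*Contours.* Call a site *clean* if all its bonds have stiffness $\kappa_\alpha$. Fix a bond $b$, and suppose $\kappa_b\ne\kappa_\alpha$. The $*$-cluster of unclean sites containing $b$ lies in an island, so it is finite. Let $A$ be this cluster with its holes filled, and let $\Gamma$ be its exterior boundary. We call $\gamma=(A,\Gamma)$ the contour of $b$.

The set $\Gamma$ is connected and clean, and it separates $A$ from the other sites. There are at most $C^k$ contours with $|\Gamma|=k$. Every site of $\Gamma$ has a mixed site within $\ell^\infty$-distance one. So (4.7) bounds the probability of $\gamma$ by $(C\epsilon^{3^{-d}})^{|\Gamma|}$, where $\epsilon$ can be made arbitrarily small by increasing $q$.

Let $F$ be the set of bonds with both ends in $A$. Let $f_\gamma$ be the conditional probability that the contour is $\gamma$, given the stiffnesses off $F$. It vanishes unless $\Gamma$ is clean. When $\Gamma$ is clean, the event in question depends only on $\kappa_F$. We estimate $f_\gamma$ in a large box, allowing stiffnesses in $[1,q]$ on the bonds that do not touch $A\cup\Gamma$.

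*A uniform bound.* Fix a spanning tree $\Sigma$ of $\Gamma$, and measure heights from its root. When $\Gamma$ is clean, the precision matrix $\mathsf S$ of the remaining heights on $\Gamma$ satisfies
$$\sum_{b'\in\Sigma}\eta_{b'}^2\le\kappa_\alpha^{-1}\langle\phi,\mathsf S\phi\rangle\le4d\sum_{x\in\Gamma}\phi_x^2\le4d|\Gamma|^2\sum_{b'\in\Sigma}\eta_{b'}^2.\tag{5.2}$$
The middle inequality follows by extending $\phi$ by zero. Hence $1\le\det(\mathsf S/\kappa_\alpha)\le(4d)^{|\Gamma|}$.

The full determinant is the product of $\det\mathsf S$, a factor depending only on $\kappa_F$, and a factor independent of $\kappa_F$. So all values of $f_\gamma$ with $\Gamma$ clean agree up to a factor $(4d)^{|\Gamma|}$, uniformly in the box. By the FKG inequality, $\nu'(\Gamma\text{ is clean})\ge2^{-2d|\Gamma|}$. Therefore
$$\sup f_\gamma\le\zeta^{|\Gamma|},\qquad\zeta=C\epsilon^{3^{-d}}.\tag{5.3}$$

*Dependence on one bond.* Let $\Gamma$ be clean, and let $e$ be a bond that does not touch $A\cup\Gamma$. The logarithmic derivative of the determinant with respect to $\log\kappa_e$ is $\Pi(e,e)$. Thus
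$$\Bigl|\frac{\partial f_\gamma}{\partial\log\kappa_e}\Bigr|\le\tfrac12f_\gamma\,\operatorname*{osc}_{\kappa_F}\Pi(e,e).$$
Write
$$E[\sqrt{\kappa_e}\,\eta_e\mid\eta_\Sigma,\kappa]=\sum_{b'\in\Sigma}v_{b'}\sqrt{\kappa_\alpha}\,\eta_{b'}.$$
By the Markov property, neither $v$ nor the conditional variance depends on $\kappa_F$. The remaining part of $\Pi(e,e)$ is $\langle v,\Pi_\Sigma v\rangle\in[0,\|v\|^2]$, where $\Pi_\Sigma$ is the restriction of $\Pi$ to $\Sigma$. Also $\Pi_\Sigma v=(\Pi(b',e))_{b'\in\Sigma}$, and (5.2) gives $\|\Pi_\Sigma^{-1}\|\le4d|\Gamma|^2$. Hence, for every choice of $\kappa_F$,
$$\Bigl|\frac{\partial f_\gamma}{\partial\log\kappa_e}\Bigr|\le C|\Gamma|^4\zeta^{|\Gamma|}\sum_{b'\in\Sigma}\Pi(b',e)^2.\tag{5.4}$$

Let $\Phi_N$ be the sum of the translates of $f_\gamma$ over $Q_N$. A bond lies in at most $|\Gamma|$ translates of $\Sigma$. Sum (5.4) over the translates and integrate in $\log\kappa_e$, using (5.1) and $0\le\Pi(e,e)\le1$. The at most $2|\Gamma|$ translates in which $e$ touches $\Gamma$ are covered by (5.3). Those with $e\in F$ do not depend on $\kappa_e$. We conclude that changing one stiffness changes $\Phi_N$ by at most $C|\Gamma|^5\zeta^{|\Gamma|}$. This bound passes to the infinite-volume specification.

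*Contraction.* Let $\Delta=\max_b|\nu(\kappa_b=q)-\nu'(\kappa_b=q)|$. In a monotone coupling of $\nu$ and $\nu'$, each bond disagrees with probability at most $\Delta$. Change the disagreeing bonds in $Q_N$ one at a time. By continuity of $f_\gamma$, the bonds outside $Q_N$ affect $\Phi_N$ by only $o(N^d)$. Hence
$$|\nu(f_\gamma)-\nu'(f_\gamma)|\le C|\Gamma|^5\zeta^{|\Gamma|}\Delta.$$
The contour events partition $\{\kappa_b\ne\kappa_\alpha\}$ almost surely under both measures. Summing over them gives
$$\Delta\le\Delta\sum_{k\ge1}Ck^5(C\zeta)^k\le\Delta/2$$
for large $q$. So $\Delta=0$ and $\nu=\nu'$. ∎

### 5.3. Proof of Theorem 2.3

In infinite volume, $c_b$ is the monotone limit of its finite-box versions. It is a non-decreasing function of the other stiffnesses. Given these, $\kappa_b$ has probabilities proportional to $w(\kappa)(\kappa+c_b)^{-1/2}$.

Let $Y(c)$ be the mean of $y=c/(\kappa+c)$ under this law with $c_b=c$. The trace of $\Pi$ is the number of interior sites, which is Foster's identity for electrical networks. Dividing by the volume and using (5.1) gives, for both signs,
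$$\sum_{i=1}^dE_{\nu^\pm}\,Y\bigl(c_{(0,e_i)}\bigr)=d-1.\tag{5.5}$$

We show that $Y$ is strictly increasing. Differentiation gives
$$cY'(c)=E[y(1-y)]-\tfrac12\operatorname{Var}(y).$$
Let $y_1=c/(1+c)$ and $y_2=c/(q+c)$ have probabilities $1-\theta$ and $\theta$, and put $A_j=\sqrt{y_j(1-y_j)}$. By the Cauchy–Schwarz inequality, $E[y(1-y)]\ge\theta(1-\theta)(A_1+A_2)^2$. Therefore
$$cY'(c)\ge\theta(1-\theta)\Bigl[(A_1+A_2)^2-\tfrac12(y_1-y_2)^2\Bigr].$$
Moreover,
$$\frac{y_1-y_2}{A_1+A_2}=\frac{\sqrt c\,(\sqrt q-1)}{\sqrt q+c}\le\frac{q^{1/4}-q^{-1/4}}2,$$
with equality only at $c=\sqrt q$. The right side is at most $\sqrt2$ exactly when $q\le(\sqrt2+\sqrt3)^4=49+20\sqrt6$. So $Y'>0$ except possibly at one point.

In a monotone coupling of $\nu^-$ and $\nu^+$ we have $c_b^-\le c_b^+$. By (5.5) and strict monotonicity, $c_b^-=c_b^+$ almost surely. The two measures then have the same one-bond marginals, so they coincide. The bijection of Section 5.1 gives the theorem. ∎
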